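\documentclass[a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\MC}{\mathsf{MC}}
\newcommand{\CUT}{\mathsf{CUT}}
\newcommand{\PSD}{\mathsf{PSD}}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\conv}{conv}

\title{\textbf{Every Compact Linear Relaxation of the Multicut Polytope\\ Has a Logarithmic Integrality Gap}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
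The multicut problem, also known as correlation clustering, asks for a decomposition of a graph that disagrees least with given attractive and repulsive edge weights.
Its relaxation by cycle inequalities has integrality gap $\Theta(\log n)$ on $n$ nodes.
Much polyhedral work aims at tightening this relaxation, by further facets or by lifting to additional variables.
We prove that no strengthening of polynomial size improves the worst case by more than a constant factor.
Every relaxation of the multicut polytope that has an extended formulation with $r$ inequalities has gap $\Omega(\log^2 n/\log(nr))$, even after it is intersected with the standard semidefinite relaxation.
The result is unconditional.
The same method shows that the logarithmic flow-cut bounds for minimum multicut, Min UnCut and sparsest cut are optimal among linear programs of polynomial size.
Its main ingredient is an exact construction of consistent local distributions from a signed measure whose moments are truncated powers.
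\end{abstract}

\tableofcontents

\section{Introduction}

A decomposition of a graph is encoded by its multicut, the set of edges that join different components.
Given attractive and repulsive weights on the edges, we look for a decomposition that minimizes the weight of the attractive edges it cuts plus the weight of the repulsive edges it leaves uncut.
This is a linear optimization problem over the multicut polytope.

The canonical relaxation of this polytope consists of the cycle inequalities.
On $n$ nodes, its optimum is within a factor $O(\log n)$ of the true optimum, and this bound is attained \cite{GVY,CGW,DEFI}.
There are two established ways to tighten it.
One is to add further classes of facets.
The other is to lift the problem to a space with more variables.
Andres, Di Gregorio, Irmai and Lange \cite{ADIL} combine the two.
They add variables for pairs of non-adjacent nodes, and their analysis of the resulting polytopes leads to new facets of the multicut polytope of the complete graph.

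We ask how much can be gained in the worst case by all such constructions together.
Is there any linear relaxation of polynomial size, in any set of variables, whose gap is $o(\log n)$?
The answer is no, and it remains no if the usual semidefinite constraint is added.

The idea is as follows.
Choose each coordinate of the hypercube independently with a small probability, and group the nodes that agree on the chosen coordinates.
Few edges are cut, and two nodes at distance $t$ stay together with a probability that decays exponentially in $t$.
This probability is never zero, so far pairs cannot be kept apart in this way.
We replace the exponential by the truncated power $\max\{0,1-t/\ell\}^K$, which vanishes for $t\ge\ell$.
The choice of coordinates is then governed by a signed measure.
However, negative weights become visible only after more than $K$ chosen coordinates have been seen, and the partition of $k$ nodes can be determined by seeing at most $k$ of them.

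\subsection{Contributions}

The results of this article are the following.
\begin{itemize}
\item Every relaxation of the multicut polytope with an extended formulation of size $r$, intersected with the standard semidefinite relaxation, has gap $\Omega(\log^2 n/\log(nr))$ (Theorem~\ref{thm:main}).
Hence the best gap attainable at polynomial size is $\Theta(\log n)$.

\item The same lower bound holds for linear formulations of the classical minimum multicut problem, even if they are tailored to the graph and the terminal pairs (Corollary~\ref{cor:terminals}).

\item The Sherali--Adams relaxation on $k$ nodes, with the semidefinite constraint, has gap $\Omega(\log n/k)$ (Theorem~\ref{thm:cube}).

\item All valid inequalities on at most $k$ nodes, with the semidefinite constraint, leave a gap of $\Omega(\log n/\min\{k,\log k+\log\log n\})$ (Theorem~\ref{thm:support}).

\item For Min UnCut and sparsest cut, the best gap of a linear relaxation of the cut polytope of polynomial size is $\Theta(\log n)$ (Theorem~\ref{thm:two}).
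\end{itemize}

These are statements about formulations, not about all polynomial-time algorithms.
They do not cover arbitrary semidefinite programs of polynomial size.

\subsection{Contents}

Section~\ref{sec:related} reviews earlier work and Section~\ref{sec:prelim} fixes terminology.
In Section~\ref{sec:local}, we introduce the signed measure and use it to construct local distributions on the hypercube.
In Section~\ref{sec:transfer}, we show that every small extended formulation contains a point close to a copy of these distributions.
Section~\ref{sec:gaps} contains the lower bounds for the multicut polytope, and Section~\ref{sec:two} those for the cut polytope.
The longer proofs are collected in Appendix~\ref{sec:proofs}.

\section{Related work}\label{sec:related}

The facets of the multicut polytope and of the equivalent clique partitioning polytope are studied by Gr\"otschel and Wakabayashi \cite{GW}, Deza, Gr\"otschel and Laurent \cite{DGL}, and Chopra and Rao \cite{CR}.
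Lifted multicut polytopes are analyzed in \cite{HLA,ADIL,NIZA}.
These works describe individual classes of inequalities.
Our results limit the joint strength of such classes.

Garg, Vazirani and Yannakakis \cite{GVY}, building on Leighton and Rao \cite{LR}, prove the logarithmic bound for minimum multicut and for Min UnCut.
It is extended to correlation clustering \cite{BBC} on general graphs in \cite{CGW,DEFI}.
The corresponding bound for sparsest cut with general demands is due to \cite{LLR,AR}.
Agarwal, Charikar, Makarychev and Makarychev \cite{ACMM} show that the semidefinite relaxation with triangle inequalities has gap $O(\sqrt{\log n})$ for Min UnCut, but $\Omega(\log n)$ for minimum multicut.
Constant-factor approximation of the latter problem is hard under the Unique Games Conjecture \cite{CKKRS}, a proof of which is announced in \cite{OpenAI}.
Unweighted complete graphs behave differently and admit a $1.387$-approximation \cite{GSS}.

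The closest earlier results concern hierarchies of relaxations.
Fernandez de la Vega and Kenyon-Mathieu \cite{FK} and Charikar, Makarychev and Makarychev \cite{CMM09,CMM10} construct local distributions by deleting edges of a graph of large girth at random.
For sparsest cut and related problems, \cite{CMM09} obtains a gap of $\Omega(\log n/(k+\log\log n))$ after $k$ rounds of the Sherali--Adams hierarchy, and a gap of $\Omega(\sqrt{\log n/(\log k+\log\log n)})$, which is the better bound for large $k$.
In \cite{CMM10}, metrics are constructed that embed into $\ell_1$ on every $k$ points but have distortion $\Omega(\log n/(\log k+\log\log n))$.
These constructions do not satisfy the semidefinite constraint.
Khot and Saket \cite{KS} and Raghavendra and Steurer \cite{RS} combine local constraints with that constraint, and their gaps for cut problems are powers of iterated logarithms.

Lower bounds for arbitrary extended formulations go back to Yannakakis \cite{Yan} and Fiorini et al.\ \cite{FMPTW}.
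Chan, Lee, Raghavendra and Steurer \cite{CLRS} and Kothari, Meka and Raghavendra \cite{KMR} transfer Sherali--Adams gaps for constraint satisfaction problems to all small linear programs.
Reductions extend this to vertex cover \cite{BFPS} and to balanced separator and sparsest cut \cite{BPR}.
For semidefinite relaxations of constraint satisfaction problems, see \cite{LRS,KL}.

The best bound for compact linear relaxations that we know how to obtain from these works is $\Omega(\log n/\log\log n)$, by combining \cite{CMM09} with \cite{KMR}.
For purely linear relaxations, our contribution is thus to remove the factor $\log\log n$ and reach the upper bound.
With the semidefinite constraint, we know of an earlier logarithmic gap only for the triangle inequalities \cite{ACMM}.

We use three known ideas.
Truncated powers are the basic multiply monotone functions of Williamson \cite{Wil}.
Orthogonal pairs in the hypercube, the theorem of Frankl and R\"odl \cite{FR} and tensor powers are standard tools for semidefinite gaps; see \cite{KG,GMPT}.
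Section~\ref{sec:transfer} adapts the transfer principle of \cite{CLRS,KMR}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are to base $2$ unless indicated otherwise.
We work with complete graphs, since a missing edge can be given weight zero.
Let $W$ be a finite set of nodes.
A labeling $y\in\Sigma^W$ partitions $W$ into classes of equal label.
Its multicut vector $x(y)\in\{0,1\}^{\binom W2}$ has $x(y)_{uv}=1$ if and only if $y_u\ne y_v$.
The \emph{multicut polytope} $\MC(W)$ is the convex hull of these vectors, with any number of labels.
The \emph{cut polytope} $\CUT(W)$ is the convex hull of those with two labels.

An \emph{instance} is a vector $\theta\in\R^{\binom W2}$. We put
\[
\cost_\theta(x)=\sum_{e:\,\theta_e>0}\theta_e\,x_e+\sum_{e:\,\theta_e<0}|\theta_e|\,(1-x_e),
\qquad
\opt(\theta)=\min_{x\in\MC(W)}\cost_\theta(x).
\]

\begin{definition}
A \emph{relaxation} is a set $R\supseteq\MC(W)$.
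Its \emph{gap}, $\gap(R)$, is the supremum of all $\rho>0$ for which there are an instance $\theta$ with $\opt(\theta)>0$ and a point $x\in R$ with $\cost_\theta(x)\le\opt(\theta)/\rho$.
\end{definition}

\begin{definition}
A polyhedron has \emph{size at most $r$} if it is the image, under an affine map, of a polyhedron defined by $r$ linear inequalities and any number of linear equations.
\end{definition}

The standard semidefinite relaxation is
\[
\PSD(W)=\bigl\{x\in\R^{\binom W2}\ \big|\ \text{the matrix }(1-x_{uv})_{u,v\in W}\text{ is positive semidefinite}\bigr\},
\]
where $x_{uu}=0$.
It is convex.
It contains $\MC(W)$, since the matrix of a partition is block diagonal with all-ones blocks.

\begin{definition}
Let $k\ge2$.
A \emph{$k$-local system} on a node set $V$ with labels $\Sigma$ consists of a probability distribution $\mu_T$ on $\Sigma^T$ for each $T\subseteq V$ with $|T|\le k$, such that $\mu_S$ is the marginal of $\mu_T$ whenever $S\subseteq T$.
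Its \emph{vector} $\tilde x$ is given by $\tilde x_{uv}=\Pr_{z\sim\mu_{\{u,v\}}}[z_u\ne z_v]$.
\end{definition}

These systems are the solutions of the Sherali--Adams relaxation on $k$ nodes.

We end this section with two classical facts about the hypercube $\{0,1\}^D$.
We write $d(u,v)$ for the Hamming distance, and call the pairs at distance $1$ its edges.

\begin{theorem}[Frankl and R\"odl \cite{FR}]\label{thm:fr}
There is a constant $\gamma\in(0,1)$ such that, for every sufficiently large multiple $D$ of $4$, every subset of $\{0,1\}^D$ without a pair at distance $D/2$ has at most $2^{(1-\gamma)D}$ elements.
\end{theorem}

\begin{theorem}[Edge-isoperimetric inequality \cite{Harper,Hart}]\label{thm:harper}
Every non-empty $A\subseteq\{0,1\}^D$ contains at most $\frac12|A|\log|A|$ edges.
\end{theorem}

\section{Local distributions from a signed measure}\label{sec:local}

In this section, we construct local systems that cut few edges and separate certain pairs with probability exactly one.

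\subsection{The signed measure}

Let $X$ be a finite set, let $\ell>0$, and let $K\ge1$ be an integer. Put
\[
\varphi(t)=\max\{0,\,1-t/\ell\}^K .
\]
By M\"obius inversion, there is a unique $\nu\colon2^X\to\R$ with
\begin{equation}\label{eq:moments}
\sum_{I\subseteq X\setminus F}\nu(I)=\varphi(|F|)\qquad\text{for all }F\subseteq X .
\end{equation}
We regard $\nu$ as a signed measure on the subsets $I$ of $X$.
Its total weight is $\varphi(0)=1$.

\begin{lemma}\label{lem:cylinder}
Let $F,J\subseteq X$ be disjoint, with $|J|\le K$.
The family $\{I\mid J\subseteq I,\ I\cap F=\emptyset\}$ has non-negative weight.
Its weight is zero if $|F|\ge\ell$.
\end{lemma}

\begin{proof}
Let $i=|J|$.
By inclusion-exclusion and \eqref{eq:moments}, the weight is
\[
\sum_{J'\subseteq J}(-1)^{|J'|}\varphi(|F|+|J'|)
=\int_{[0,1]^i}(-1)^i\varphi^{(i)}(|F|+t_1+\dots+t_i)\,dt .
\]
The identity holds because $\varphi^{(K-1)}$ is locally Lipschitz.
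The function $(-1)^i\varphi^{(i)}(t)$ is a positive multiple of $(1-t/\ell)^{K-i}$ for $t<\ell$, and it is zero for $t>\ell$.
This gives the first claim.
If $|F|\ge\ell$, every term on the left is zero.
\end{proof}

We apply the lemma through decision trees.
Such a tree examines an unknown $I\subseteq X$ by questions ``is $i\in I$?'' and never repeats a question.

\begin{lemma}\label{lem:tree}
Let $f$ be a function on $2^X$ that is computed by a decision tree with at most $K$ positive answers on every path.
Then the image of $\nu$ under $f$ is a probability distribution.
It is supported on values of $f$ at leaves that are reached with fewer than $\ell$ negative answers.
\end{lemma}

\begin{proof}
The leaves partition $2^X$ into families as in Lemma~\ref{lem:cylinder}, with $J$ the positive and $F$ the negative answers.
The function $f$ is constant on each of them.
\end{proof}

The number of negative answers is not restricted in the hypothesis.
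This is why $K$ can be chosen independently of $|X|$ below.

\subsection{The hypercube}

For a sufficiently large multiple $D$ of $4$, we define an instance $\theta^D$ on $V=\{0,1\}^D$.
Every edge has weight $1/(D2^{D-1})$, so the attractive weights sum to $1$.
Every pair at distance $D/2$ has weight $-1$.
All other pairs have weight $0$.

\begin{lemma}\label{lem:opt}
We have $\opt(\theta^D)\ge\gamma$.
\end{lemma}

\begin{proof}
If a class of a partition contains a pair at distance $D/2$, the cost is at least $1$.
Otherwise, every class has at most $2^{(1-\gamma)D}$ nodes, by Theorem~\ref{thm:fr}.
By Theorem~\ref{thm:harper}, at most $(1-\gamma)D2^{D-1}$ edges are then uncut.
\end{proof}

For $I\subseteq\{1,\dots,D\}$, write $u\sim_Iv$ if $u$ and $v$ agree on all coordinates in $I$ or differ on all of them.
This is an equivalence relation on $V$.
Including the second alternative is what makes the next construction positive semidefinite.

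\begin{theorem}\label{thm:cube}
Let $k\ge2$, and let $K$ be the even number in $\{k,k+1\}$.
There is a $k$-local system on $V=\{0,1\}^D$, with $2^D$ labels, whose vector satisfies
\begin{equation}\label{eq:kernel}
1-\tilde x_{uv}=\Bigl(1-\frac{2d(u,v)}{D}\Bigr)^{K}\qquad\text{for all }u,v\in V .
\end{equation}
Moreover, $\tilde x\in\PSD(V)$ and $\cost_{\theta^D}(\tilde x)\le2K/D$.
\end{theorem}

The proof is in Appendix~\ref{sec:proofs}.
Together with Lemma~\ref{lem:opt}, it shows that the Sherali--Adams relaxation on $k$ nodes, with the semidefinite constraint, has gap at least $\gamma D/(2k+2)$ on $2^D$ nodes.

\section{From local distributions to extended formulations}\label{sec:transfer}

In this section, we pass from local systems to arbitrary small polyhedra.
As in \cite{CLRS,KMR}, a small instance is placed at a random position in a polynomially larger node set.
We need many labels, and we need to know the resulting point well enough to check the semidefinite constraint.
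We therefore state and prove a suitable version of the transfer principle.

Let $V$ have $s$ nodes and let $\Sigma$ have $q$ labels.
Let $W$ be partitioned into blocks $W_v$, $v\in V$, of at least $m$ nodes each.
A \emph{selector} $j$ picks one node $j_v\in W_v$ from each block.
For a function $b$ on $\Sigma^W$ and $z\in\Sigma^V$, let $b_j(z)$ be the average of $b(y)$ over all $y$ with $y_{j_v}=z_v$ for every $v$.
The next lemma says that, for a uniformly random selector, $b_j$ is close to a sum of non-negative functions of few labels.

\begin{lemma}\label{lem:junta}
Let $b\colon\Sigma^W\to[0,1]$.
For each selector $j$, we can write $b_j=\sum_{S\subseteq V}g_{j,S}$, where $g_{j,S}(z)$ is non-negative and depends only on $(z_v)_{v\in S}$, in such a way that
\[
\E_j\bigl[g_{j,S}(z)^2\bigr]\le(4q/m)^{|S|}\qquad\text{for all }S\subseteq V\text{ and }z\in\Sigma^V .
\]
\end{lemma}

Given $\tilde x\in\R^{\binom V2}$ and an injection $j\colon V\to W$, define $x^j\in\R^{\binom W2}$ by $x^j_{j_uj_v}=\tilde x_{uv}$, and $x^j_e=1-1/q$ for all other pairs $e$.

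\begin{proposition}\label{prop:transfer}
Let $s\ge6$, $2\le q\le s$, $k\ge2$ and $|W|\ge s^{14}$.
Let $\tilde x$ be the vector of a $k$-local system on $V$ with labels $\Sigma$.
Let $Q$ be a polyhedron of size at most $s^k$ that contains $x(y)$ for every $y\in\Sigma^W$.
Then there are an injection $j\colon V\to W$ and a point $x^\circ\in\conv\{x(y)\mid y\in\Sigma^W\}$ such that
\begin{equation}\label{eq:point}
x'=\frac{x^j+s^{-3}x^\circ}{1+s^{-3}}\in Q .
\end{equation}
\end{proposition}

Both statements are proved in Appendix~\ref{sec:proofs}.

\section{Integrality gaps for the multicut polytope}\label{sec:gaps}

\subsection{Compact relaxations}

We can now prove the main result.

\begin{theorem}\label{thm:main}
There is a constant $c>0$ such that the following holds for all sufficiently large $n$.
If $|W|=n$ and $Q\supseteq\MC(W)$ is a polyhedron of size at most $r$, where $r\ge1$, then
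\[
\gap\bigl(Q\cap\PSD(W)\bigr)\ \ge\ c\,\frac{\log^2n}{\log(nr)} .
\]
\end{theorem}

\begin{proof}
Let $D$ be the largest multiple of $4$ with $2^{14D}\le n$.
Put $s=q=2^D$ and $k=2+\lfloor(\log r)/D\rfloor$, so that $r\le s^k$.
Apply Proposition~\ref{prop:transfer} to the system of Theorem~\ref{thm:cube}, and let $j$, $x^\circ$ and $x'$ be as in \eqref{eq:point}.

First, we show that $x'\in\PSD(W)$.
As $x^\circ\in\MC(W)$, it suffices to consider $x^j$.
The matrix $M=(1-\tilde x_{uv})_{u,v\in V}$ is positive semidefinite.
By \eqref{eq:kernel}, its entries are non-negative and all its rows have the same sum, which is at least $1$.
Hence the all-ones vector is an eigenvector with eigenvalue at least $1$, and subtracting $1/s$ from every entry of $M$ leaves it positive semidefinite.
Now subtract $1/s$ from every entry of the matrix $(1-x^j_{uv})_{u,v\in W}$.
The result is block diagonal.
One block is the matrix just considered, and the other is $1-1/s$ times an identity matrix.
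Adding the constant $1/s$ back preserves semidefiniteness, so $x^j\in\PSD(W)$.

Next, let $\theta$ be the instance with $\theta_{j_uj_v}=\theta^D_{uv}$ and weight zero on all other pairs.
By Lemma~\ref{lem:opt}, $\opt(\theta)\ge\gamma$.
The absolute weights sum to at most $s^2$, so $\cost_\theta(x^\circ)\le s^2$.
Therefore,
\[
\cost_\theta(x')\le\frac{2(k+1)}D+\frac1s\le\frac{4k}D .
\]
The gap is thus at least $\gamma D/(4k)\ge\gamma D^2/(8D+4\log r)$.
For large $n$, we have $(\log n)/15\le D\le(\log n)/14$, and the claim follows with $c=\gamma/900$.
\end{proof}

The triangle and box inequalities form a relaxation of size $O(n^3)$ and gap $O(\log n)$ \cite{CGW,DEFI}.
So the bound is tight for polynomial size.

\begin{corollary}
For every fixed $a>3$, the smallest gap of a polyhedral relaxation of size at most $n^a$ is $\Theta(\log n)$.
This holds with or without the semidefinite constraint.
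\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} also applies to some classes of exponentially many inequalities.
Suppose a class of valid inequalities states that all walks between two nodes of an auxiliary digraph have at least a given length, where the digraph has polynomial size and its arc lengths are affine in $x$.
Node potentials then give a formulation of polynomial size.
Shortest-walk routines of this kind are used to separate the $2$-chorded and half-chorded odd cycle inequalities \cite{Mul,ADIL}.
\end{remark}

In the classical minimum multicut problem, we are given a graph with edge capacities and a list of terminal pairs.
We look for an edge set of minimum capacity whose removal separates every pair.
Here, a formulation may depend on everything except the capacities.

\begin{corollary}\label{cor:terminals}
For every sufficiently large $n$, there is a graph on at most $n^2$ nodes, with terminal pairs, that has the following property.
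Let $Q'$ be a polyhedron of size at most $r\ge1$ that contains the characteristic vectors of all edge sets separating the pairs.
Then the gap of $Q'$, over all non-negative capacities, is at least $c\log^2n/\log(nr)$.
\end{corollary}

\begin{proof}
We use the reduction of \cite{DEFI}.
Take the complete graph on a set $W$ of $n$ nodes.
For each edge $e=uv$, add a node $t_e$, a pendant edge $t_eu$ and the terminal pair $(t_e,v)$.
Put $Q=\{x\mid(x,\mathbf 1-x)\in Q'\}$, where the second group of coordinates belongs to the pendant edges.
Then $Q$ has size at most $r$ and contains $\MC(W)$.

Given $\theta$, assign capacity $\max\{\theta_e,0\}$ to $e$ and capacity $\max\{-\theta_e,0\}$ to its pendant edge.
The capacity of $(x,\mathbf 1-x)$ is $\cost_\theta(x)$.
Removing a separating edge set partitions $W$ into components.
The set contains every edge between two components and the pendant edge of every pair inside a component.
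So its capacity is at least $\opt(\theta)$, and Theorem~\ref{thm:main} applies to $Q$.
\end{proof}

\subsection{Inequalities with small support}

Theorem~\ref{thm:main} gives no information once $r$ exceeds $n^{O(\log n)}$.
For inequalities in the original variables, we can go much further.
Let $R_k(W)$ be the set of all $x\in\PSD(W)$ whose restriction to $\binom T2$ lies in $\MC(T)$ for every $T\subseteq W$ with $|T|\le k$.
It satisfies every valid inequality on at most $k$ nodes.
Its gap therefore bounds the strength of any cutting plane method that adds only such inequalities.

\begin{theorem}\label{thm:support}
There is a constant $c'>0$ such that, for all sufficiently large $n=|W|$ and all $k\ge2$,
\[
\gap\bigl(R_k(W)\bigr)\ \ge\ \frac{c'\log n}{\min\{k,\ \log k+\log\log n\}} .
\]
\end{theorem}

The proof is in Appendix~\ref{sec:proofs}.
In particular, all facets on polylogarithmically many nodes together gain at most a factor $O(\log\log n)$.
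A constant gap requires inequalities on $n^{\Omega(1)}$ nodes.

\section{Two clusters}\label{sec:two}

In this section, we turn to the cut polytope.
Min UnCut is the problem of minimizing $\cost_\theta$ over $\CUT(W)$ for $\theta\le0$.
Sparsest cut is the problem of minimizing $w^\top x/h^\top x$ over the cuts $x$ with $h^\top x>0$, for capacities $w\ge0$ and demands $h\ge0$.
For both problems, the gap of a relaxation $Q\supseteq\CUT(W)$ is defined as before, by comparing the optimum over cuts with the objective values of points of $Q$.

We replace the hypercube by an expander of large girth, and apply the signed measure to its edges.

\begin{theorem}[Lubotzky, Phillips and Sarnak \cite{LPS}]\label{thm:lps}
For every prime $p\equiv1\pmod{20}$, there is a $6$-regular graph on $p(p^2-1)/2$ nodes with girth at least $2\log_5p$.
Except for the simple eigenvalue $6$, all its eigenvalues have absolute value at most $2\sqrt5$.
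\end{theorem}

\begin{theorem}\label{thm:two}
There is a constant $c''>0$ such that the following holds for all sufficiently large $n=|W|$.
Every polyhedron $Q\supseteq\CUT(W)$ of size at most $r\ge1$ has gap at least $c''\log^3n/\log^2(nr)$, both for Min UnCut and for sparsest cut.
\end{theorem}

The proof is in Appendix~\ref{sec:proofs}.
The metric relaxation has size $O(n^3)$ and gap $O(\log n)$ for both problems \cite{GVY,LLR,AR}, so it is optimal at polynomial size up to a constant factor.

Unlike Theorem~\ref{thm:main}, this result cannot allow the semidefinite constraint.
The semidefinite relaxation of Min UnCut has gap $O(\sqrt{\log n})$ \cite{ACMM}.
For two clusters, it therefore beats every compact linear program by a factor $\Omega(\sqrt{\log n})$ in the worst case.

\section{Conclusion}

We have determined the best integrality gap that a linear relaxation of polynomial size can attain for the multicut problem.
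It is $\Theta(\log n)$, and the cycle inequalities attain it.
Further facets and lifted variables can help on particular instances.
As long as they admit a compact formulation, they do not change the order of the worst case, even in combination with the standard semidefinite constraint.

Two questions are left open by our method.
First, the dependence on the size $r$ may be far from optimal.
The loss of a factor $k$ in Theorem~\ref{thm:cube} arises because $k$ nodes can reveal $k$ chosen coordinates.
A consistent construction that loses only $\log k$ would extend Theorem~\ref{thm:main} to formulations of subexponential size.
Second, we do not know whether an arbitrary semidefinite program of polynomial size can have gap $o(\log n)$.

\appendix
\section{Proofs}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
Let $\nu$ be the signed measure \eqref{eq:moments} with $X=\{1,\dots,D\}$, $\ell=D/2$ and exponent $K$.
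Fix a non-empty $T\subseteq V$ with $|T|\le k$.
We describe a decision tree that computes the partition of $T$ into the classes of $\sim_I$.

Ask about $1,2,\dots$ until the first positive answer, say at $i_0$.
If there is none, then $I=\emptyset$ and $T$ is a single class.
Otherwise, for $u\in T$, let $u'=u$ if $u_{i_0}=0$, and let $u'$ be the complement of $u$ if $u_{i_0}=1$.
Then $u\sim_Iv$ if and only if $u'$ and $v'$ agree on $I$.

Start with the partition $\{T\}$ and go through $i=i_0+1,\dots,D$.
Ask about $i$ only if some current class contains $u,v$ with $u'_i\ne v'_i$.
If the answer is positive, split every class according to the value of $u'_i$.
Two nodes that are separated in this way differ on a coordinate in $I$.
Two nodes that end in the same class agree on every $i\in I$, since otherwise $i$ would have been asked about and would have separated them.
So the final partition is the required one.

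Each positive answer after the first increases the number of classes.
Hence there are at most $|T|\le K$ positive answers.
By Lemma~\ref{lem:tree}, the image of $\nu$ is a probability distribution on the partitions of $T$.
Define $\mu_T$ by drawing a partition from this distribution and labeling its classes by a uniformly random injection into $\Sigma$.
This is possible since $|\Sigma|=2^D\ge|T|$.

For $S\subseteq T$, the partition of $S$ by $\sim_I$ is the restriction of that of $T$, for every $I$.
Also, a restriction of a uniformly random injection is a uniformly random injection.
So $\mu_S$ is the marginal of $\mu_T$.

Now let $\Delta$ be the set of coordinates in which $u$ and $v$ differ, and let $t=|\Delta|$.
We have $u\sim_Iv$ if and only if $I$ avoids $\Delta$ or $I$ avoids $X\setminus\Delta$.
Both hold only for $I=\emptyset$, which has weight $\varphi(D)=0$.
By \eqref{eq:moments},
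\[
1-\tilde x_{uv}=\varphi(t)+\varphi(D-t)=\max\{0,1-2t/D\}^K+\max\{0,2t/D-1\}^K .
\]
As $K$ is even, this is \eqref{eq:kernel}.

Let $\hat u=D^{-1/2}((-1)^{u_i})_i$.
Then $\langle\hat u,\hat v\rangle=1-2d(u,v)/D$.
Hence \eqref{eq:kernel} is the Gram matrix of the tensor powers $\hat u^{\otimes K}$, and $\tilde x\in\PSD(V)$.
Finally, $\tilde x_{uv}=1$ for the pairs at distance $D/2$, and $\tilde x_{uv}=1-(1-2/D)^K\le2K/D$ for the edges.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:junta}]
We write $\|\cdot\|$ for the $L^2$ norm under uniformly random labels.
Let $f\ge0$ be a function of the labels in some of the blocks, including $W_v$.
Let $\bar f$ be its average over the labels in $W_v$.
For $w\in W_v$ and $\sigma\in\Sigma$, let $A_{w,\sigma}f$ be its average over the labels in $W_v$ subject to $y_w=\sigma$.
Put
\[
B_wf=\min_{\tau\in\Sigma}A_{w,\tau}f,\qquad C_{w,\sigma}f=A_{w,\sigma}f-B_wf .
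\]
Both are non-negative functions of the labels in the remaining blocks.
Since $0\le B_wf\le\bar f$,
\begin{equation}\label{eq:B}
\|B_wf\|\le\|f\| .
\end{equation}

Fix the labels outside $W_v$.
The functions $y\mapsto A_{w,y_w}f-\bar f$, for $w\in W_v$, are the orthogonal projections of $f$ onto mutually orthogonal subspaces.
By Bessel's inequality,
\[
\sum_{w\in W_v}\frac1q\sum_{\tau\in\Sigma}(A_{w,\tau}f-\bar f)^2\le\overline{f^2} .
\]
Also, $C_{w,\sigma}f\le2\max_\tau|A_{w,\tau}f-\bar f|$.
Averaging over the labels outside $W_v$, we obtain for every $\sigma$
\begin{equation}\label{eq:C}
\frac1{|W_v|}\sum_{w\in W_v}\|C_{w,\sigma}f\|^2\le\frac{4q}m\,\|f\|^2 .
\end{equation}

Identify $V$ with $\{1,\dots,s\}$ and fix $j$ and $z$.
Put $f^0_\emptyset=b$.
For $v=1,\dots,s$ and $S\subseteq\{1,\dots,v\}$, define
\[
f^v_S=
\begin{cases}
B_{j_v}f^{v-1}_S&\text{if }v\notin S,\\
C_{j_v,z_v}f^{v-1}_{S\setminus\{v\}}&\text{if }v\in S .
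\end{cases}
\]
Each $f^v_S$ is non-negative.
It depends on $z$ only through $(z_u)_{u\in S}$, and on $j$ only through $j_1,\dots,j_v$.
The operators $A_{w,\sigma}$ are linear and $A_{w,\sigma}f=B_wf+C_{w,\sigma}f$.
By induction,
\[
\sum_{S}f^v_S=A_{j_v,z_v}\cdots A_{j_1,z_1}b .
\]
For $v=s$, the right-hand side is the number $b_j(z)$.
Put $g_{j,S}(z)=f^s_S$.

The nodes $j_1,\dots,j_s$ are independent and uniform in their blocks.
By \eqref{eq:B} and \eqref{eq:C}, step $v$ multiplies the expected squared norm by at most $1$ if $v\notin S$, and by at most $4q/m$ if $v\in S$.
As $\|b\|\le1$, the bound follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transfer}]
We proceed in three steps.

\emph{A linear functional.}
For $g\colon\Sigma^V\to\R$ and $S\subseteq V$, let
\[
g^{=S}=\sum_{U\subseteq S}(-1)^{|S\setminus U|}\,\E[g\mid z_U],
\]
where the conditional expectations refer to uniform labels.
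This function depends only on $z_S$, and $\|g^{=S}\|_\infty\le2^{|S|}\|g\|_\infty$.
Define
\[
L(g)=\sum_{|S|\le k}\E_{\mu_S}\bigl[g^{=S}\bigr].
\]
Then $L$ is linear, and
\begin{equation}\label{eq:norm}
|L(g)|\le\sum_{i=0}^k\binom si2^i\,\|g\|_\infty\le(3s)^k\|g\|_\infty .
\end{equation}
Suppose $g$ depends only on $z_T$, with $|T|\le k$.
Then $g^{=S}=0$ unless $S\subseteq T$, and $g=\sum_{S\subseteq T}g^{=S}$.
By consistency of the local system,
\begin{equation}\label{eq:agree}
L(g)=\E_{\mu_T}[g].
\end{equation}
In particular, $L(1)=1$, and $L(g)\ge0$ for every non-negative $g$ of this kind.

\emph{Non-negative functions are almost preserved.}
Partition $W$ into $s$ blocks of at least $m=s^{13}$ nodes each.
Let $b\colon\Sigma^W\to[0,1]$, and decompose $b_j$ as in Lemma~\ref{lem:junta}.
Bound the maximum of $g_{j,S}$ by the sum of its $q^{|S|}$ values, and apply the Cauchy--Schwarz inequality to each.
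This gives
\[
\E_j\|g_{j,S}\|_\infty\le q^{|S|}(4q/m)^{|S|/2}\le(2s^{-5})^{|S|}.
\]
Put $\varepsilon_j(b)=(3s)^k\sum_{|S|>k}\|g_{j,S}\|_\infty$.
By \eqref{eq:norm} and \eqref{eq:agree}, we have $L(b_j)\ge-\varepsilon_j(b)$.
Since $s\ge6$,
\begin{equation}\label{eq:error}
\E_j\,\varepsilon_j(b)\le(3s)^k\sum_{i>k}(2s^{-4})^i\le4s^{-4}(6s^{-3})^k\le s^{-2k-3}.
\end{equation}

\emph{The point.}
Write $Q=\pi(P)$, where $\pi$ is affine and $P$ is defined by equations and $r$ inequalities.
We may assume $1\le r\le s^k$.
For each $y\in\Sigma^W$, choose $\xi(y)\in P$ with $\pi(\xi(y))=x(y)$.
Let $\beta_i$ be the largest slack of the $i$-th inequality at any $\xi(y)$, attained at $y^i$.
Write the slack of this inequality at $\xi(y)$ as $\beta_ib^i(y)$, with $b^i\colon\Sigma^W\to[0,1]$.
By \eqref{eq:error}, there is a selector $j$ with
\[
\sum_{i=1}^r\varepsilon_j(b^i)\le r\,s^{-2k-3}\le s^{-3}/r .
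\]

Define $\xi^j$ by applying the functional $b\mapsto L(b_j)$ to each coordinate of the map $y\mapsto\xi(y)$.
As $L(1)=1$, the point $\xi^j$ is an affine combination of the points $\xi(y)$.
So it satisfies the equations of $P$.
Its slack in the $i$-th inequality is $\beta_iL(b^i_j)\ge-\beta_is^{-3}/r$.
The point $\xi^\circ=\frac1r\sum_i\xi(y^i)$ lies in $P$ and has slack at least $\beta_i/r$ in that inequality.
Consequently,
\[
\frac{\xi^j+s^{-3}\xi^\circ}{1+s^{-3}}\in P .
\]

Put $x^\circ=\pi(\xi^\circ)$.
It remains to show $\pi(\xi^j)=x^j$.
The coordinate $e$ of $\pi(\xi^j)$ is $L(b_j)$ for the function $b(y)=x(y)_e$.
If $e=j_uj_v$, then $b_j(z)$ is the indicator of $z_u\ne z_v$, and \eqref{eq:agree} gives $\tilde x_{uv}$.
Otherwise, one node of $e$ has an independent uniform label, so $b_j$ is the constant $1-1/q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:support}]
Let $D$ be the largest multiple of $4$ with $2^D\le n$, and identify $V=\{0,1\}^D$ with a subset of $W$.
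A point of $R_k(V)$ extends to a point of $R_k(W)$ by giving the value $1$ to all new pairs.
We extend $\theta^D$ by zeros.
By Lemma~\ref{lem:opt}, it suffices to find points of $R_k(V)$ of cost $O(k/D)$ and of cost $O((\log k+\log D)/D)$.
The first is the vector of Theorem~\ref{thm:cube}.

For the second, put
\[
\eta=\frac1D,\qquad\eta'=\frac\eta{k^2},\qquad\tau=\frac\eta{k^4},\qquad K=\lceil1+2\log D+6\log k\rceil,\qquad\varepsilon=2^{1-K}.
\]
Then $\varepsilon\le\eta'\tau$.
Draw $K$ coordinates independently and uniformly, let $I$ be the set drawn, and partition $V$ by $\sim_I$.
With $a_{uv}=1-2d(u,v)/D$, the probability that $u\sim_Iv$ is
\[
p_{uv}=\Bigl(\frac{1+a_{uv}}2\Bigr)^K+\Bigl(\frac{1-a_{uv}}2\Bigr)^K=\varepsilon\sum_{i\text{ even}}\binom Ki a_{uv}^i .
\]
Every entrywise power of the Gram matrix $(a_{uv})$ is positive semidefinite.
Hence $(p_{uv}-\varepsilon)_{u,v\in V}$ is positive semidefinite.
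Its entries are non-negative and vanish at distance $D/2$.

For $u\ne v$, put $M_{uv}=(1-\eta)(p_{uv}-\varepsilon)$ and $x_{uv}=1-M_{uv}$.
Raising the diagonal to $1$ preserves semidefiniteness, so $x\in\PSD(V)$.
The pairs at distance $D/2$ have $x_{uv}=1$.
For an edge, $p_{uv}\ge1-K/D$, so $x_{uv}\le\eta+\varepsilon+K/D\le(K+2)/D$.
Thus $x$ has the required cost.

It remains to realize $M$ on a set $T$ of at most $k$ nodes by a random partition.
Call a pair in $T$ \emph{rare} if $p_{uv}\le\tau$.
With probability $1-\eta-\eta'$, draw the partition of $T$ by $\sim_I$, and replace it by the partition into singletons if it joins a rare pair.
Let $p'_{uv}$ be the probability that this branch is taken and joins $u$ and $v$.

For a rare pair, $p'_{uv}=0\le M_{uv}\le\tau$.
For any other pair,
\[
p'_{uv}\le(1-\eta-\eta')p_{uv}\le(1-\eta)p_{uv}-\eta'\tau\le M_{uv}.
\]
A replacement occurs with conditional probability at most $k^2\tau$, so $p'_{uv}\ge(1-\eta-\eta')(p_{uv}-k^2\tau)$.
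In both cases,
\[
0\le M_{uv}-p'_{uv}\le\eta'+k^2\tau=2\eta/k^2 .
\]
These differences sum to at most $\eta$ over the pairs in $T$.
For each pair, give probability $M_{uv}-p'_{uv}$ to the partition whose only non-singleton class is $\{u,v\}$.
Give the remaining probability to the partition into singletons.
Every pair is now joined with probability exactly $M_{uv}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $p\equiv1\pmod{20}$ be the largest prime for which $s=p(p^2-1)/2$ satisfies $s^{14}\le n$.
By the prime number theorem for arithmetic progressions, $\log s=\Theta(\log n)$.
Let $H=(V,E)$ be the graph of Theorem~\ref{thm:lps}. Put
\[
\ell=\lfloor\log_5p\rfloor,\qquad k=2+\lfloor\log r/\log s\rfloor,\qquad K=k^2 .
\]
Then $r\le s^k$ and $\ell/K=\Omega(\log^3n/\log^2(nr))$.
We show that both gaps are $\Omega(\ell/K)$.

\emph{Local systems.}
Let $\nu$ be the signed measure \eqref{eq:moments} with $X=E$.
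The girth is at least $2\ell$, so two nodes are joined by at most one path of length less than $\ell$.
Call them \emph{linked} if this path exists and avoids $I$.

Fix $T$ with $|T|\le k$.
For each pair in $T$ that has such a path, walk along it, asking about every edge not yet asked about, and stop at the first edge in $I$.
This determines the linked pairs in $T$ with at most $\binom k2\le K$ positive answers.
By Lemma~\ref{lem:tree}, we obtain a probability distribution on relations on $T$.
It is supported on leaves at which the set $F$ of negative answers has fewer than $\ell$ edges.

At such a leaf, $F$ is a forest, and two nodes of $T$ are linked if and only if they are connected in $F$.
Indeed, the path of a linked pair has been asked about completely, and every path in $F$ is shorter than $\ell$.
So being linked is an equivalence relation, and distances within a class are distances in $F$.

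Fix $\sigma\in\{-1,1\}$.
In each class, exactly two labelings by $\pm1$ satisfy $z_v=\sigma^{\operatorname{dist}(u,v)}z_u$ for all $u,v$ in the class.
Choose one of them uniformly, independently for the different classes.
Both the distribution of the relation and this rule commute with restriction to subsets of $T$.
We thus obtain a $k$-local system with two labels.
The ends of an edge are linked with probability $\varphi(1)\ge1-K/\ell$.
Nodes at distance at least $\ell$ are never linked.

Apply Proposition~\ref{prop:transfer} with $q=2$, obtaining $j$ and $x'\in Q$.
As before, we place instances on $V$ at the nodes $j_v$ and extend them by zeros.

\emph{Min UnCut.}
Take $\sigma=-1$, and let $\theta_e=-1/|E|$ for $e\in E$.
Linked neighbors receive different labels, so
\[
\cost_\theta(x')\le K/\ell+s^{-3}\le2K/\ell .
\]
The normalized adjacency matrix of $H$ has no eigenvalue below $-\sqrt5/3$.
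Hence every cut leaves at least a fraction $(1-\sqrt5/3)/2>1/8$ of the edges uncut.
The gap is at least $\ell/(16K)$.

\emph{Sparsest cut.}
Take $\sigma=1$.
Let $w_e=1/|E|$ for $e\in E$, and let $h_{uv}=2/s^2$ for all pairs in $V$.
By the eigenvalue bound, every cut $x$ satisfies $w^\top x\ge(1-\sqrt5/3)\,h^\top x\ge h^\top x/4$.

On the other hand, $w^\top x'\le2K/\ell$ as above.
At most $2\cdot5^{\ell}\le2p\le s/2$ nodes lie at distance less than $\ell$ from any given node.
All other pairs have $\tilde x_{uv}=1/2$.
So $h^\top\tilde x\ge1/4$ and $h^\top x'\ge1/8$.
The gap is at least $\ell/(64K)$.
\end{proof}

\end{document}
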